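# The Etingof–Gan–Oblomkov conjectures on generalized double affine Hecke algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjectures of Etingof, Gan and Oblomkov on generalized double affine Hecke algebras of higher rank, including types $\tilde E_6,\tilde E_7,\tilde E_8$. These algebras are free over their parameter rings. In affine type, when $q$ is a root of unity, they are finite over their centres and generically Azumaya. For $q=1$ the Satake isomorphism holds, and the centre is generically the coordinate ring of a character variety. We prove freeness and finiteness over the centre for the Hecke algebras of all complex crystallographic groups.

## 1. Introduction

### The problem

Let $D$ be a star-shaped graph that is not a finite Dynkin diagram. Let its legs have $e_1,\dots,e_m$ vertices, counting the node, and let $n\ge2$. The generalized double affine Hecke algebra $H_n$ of [EGO] is generated over $\mathbb C[u_{kj}^{\pm1},t^{\pm1}]$ by invertible elements $U_1,\dots,U_m,T_1,\dots,T_{n-1}$. The $T_i$ satisfy the braid relations of type A. With $J=T_1\cdots T_{n-1}^2\cdots T_1$, the other relations are

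$$U_1\cdots U_mJ=1,\qquad [U_k,T_i]=0\ \ (i\ge2),\qquad [U_k,T_1U_kT_1]=0,$$
$$[U_k,T_1^{-1}U_jT_1]=0\ \ (k<j),\qquad \prod_{j=1}^{e_k}(U_k-u_{kj})=0,\qquad T_i-T_i^{-1}=t-t^{-1}.$$

The graph is affine when $(e_k)$ is $(2,2,2,2)$, $(3,3,3)$, $(2,4,4)$ or $(2,3,6)$. In that case put $\ell=e_m$ and $q=\prod_{k,j}u_{kj}^{-\ell/e_k}$.

The elements $U_m,T_1,\dots,T_{n-1}$ satisfy the relations of the Ariki–Koike algebra $\mathsf H$, which is free of rank $n!\ell^n$ [AK]. Let $\mathbf e\in\mathsf H$ be the central idempotent of the character $U_m\mapsto u_{m\ell}$, $T_i\mapsto t$, when that character splits off.

Let $\mathcal M(u,t)$ be the variety of solutions of $X_1\cdots X_m=1$ in $GL_{n\ell}(\mathbb C)$, up to conjugation, where the $X_k$ are semisimple with the following eigenvalues.

- For $k<m$, each $u_{kj}$ has multiplicity $n\ell/e_k$.
- For $k=m$, each $u_{mj}$ with $j<\ell$ has multiplicity $n$, while $u_{m\ell}t^{-2}$ has multiplicity $n-1$ and $u_{m\ell}t^{2n-2}$ has multiplicity $1$.

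**Theorem 1.** For every $D$, the algebra $H_n$ is free over $\mathbb C[u^{\pm1},t^{\pm1}]$. For affine $D$, the specialization $H_n(u,t)$ and its centre $Z(u,t)$ have the following properties.

1. $H_n(u,t)$ is Noetherian of Gelfand–Kirillov dimension $2n$.
2. It is PI if and only if $q$ is a root of unity. If $q$ has order $N$, its PI degree is $n!(N\ell)^n$.
3. If $q$ is a root of unity, it is a finite $Z(u,t)$-module.
4. If $q$ is a root of unity and $(u,t)$ is generic, it is Azumaya, and $\operatorname{Spec}Z(u,t)$ is smooth and irreducible of dimension $2n$.
5. If $q=1$, then $z\mapsto z\mathbf e$ is an isomorphism $Z(u,t)\to\mathbf eH_n(u,t)\mathbf e$ whenever $\mathbf e$ is defined.
6. If $q=1$ and $(u,t)$ is generic, every simple module restricts to the regular $\mathsf H$-module, and $\operatorname{Spec}Z(u,t)\cong\mathcal M(u,t)$.

Here *generic* means in a nonempty Zariski open subset of the locus with the given $q$. We do not describe that subset explicitly. *Very general* will mean outside countably many proper closed subsets.

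### Previous results

Theorem 1 contains the algebraic PBW conjecture of [EGO], its Conjecture 5.1.1, and its conjectural parametrization of simple modules.

Rank one was treated by Etingof, Oblomkov and Rains [EOR]. In type $\tilde D_4$, $H_n$ is the $C^\vee C_n$ algebra of Sahi [Sah], which has a polynomial representation. In that type Chalykh and Ryan [CR] proved the character variety statement, following Oblomkov's work in type A [Ob].

For general $D$, flatness was known over formal power series in the parameters [E, EGO]. The recent Floer-theoretic description [HKTY] is also formal. Families of representations at $q=1$ were constructed in [EGO, EM].

The type $\tilde E$ conjecture is recorded as open in [CR]. Dal Martello [DM] records the freeness conjecture as open, and asks whether freeness holds for all complex crystallographic reflection groups. We answer that question too.

### Two general theorems

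Let $X$ be a complete, simply connected Hermitian manifold of nonpositive sectional curvature. Let $\Gamma$ be a discrete, virtually torsion-free group of holomorphic isometries.

A *mirror* is a complex hypersurface $Y$ that is the fixed set of an element of $\Gamma$. Its pointwise stabilizer is generated by a rotation $s_Y$ through $2\pi/e_Y$. Assume that there are finitely many orbits of mirrors, and let $X^\circ$ be the complement of the mirrors.

Fix $x\in X^\circ$. The braid group $B$ consists of pairs $(\gamma,g)$, where $g\in\Gamma$ and $\gamma$ is a homotopy class of paths in $X^\circ$ from $x$ to $gx$. A *braid reflection* about $Y$ follows a path $\eta$ to a point near a generic point of $Y$, turns through $2\pi/e_Y$, and follows $s_Y\eta$ backwards.

Let $\mathbf R=\mathbb Z[\delta_Y^{\pm1},a_{Y,j}]$, with variables depending only on the orbit of $Y$. The Hecke algebra $\mathbf H$ is the quotient of $\mathbf R[B]$ by the relations

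$$\sigma^{e_Y}=\delta_Y+\sum_{j=1}^{e_Y-1}a_{Y,j}\sigma^j\tag{1}$$

for braid reflections $\sigma$ about $Y$.

**Theorem 2.** $\mathbf H$ has an $\mathbf R$-basis $\{b_g\}_{g\in\Gamma}$, where $b_g\in B$ lifts $g$.

For finite reflection groups this is the Broué–Malle–Rouquier freeness theorem, known through the classification (see [CCPP]). Our proof does not use the classification.

Now let $\Gamma$ act cocompactly on $V=\mathbb C^n$, with translation lattice $\Lambda$ and point group $W=\Gamma/\Lambda$. Fix values $\delta_Y\in\mathbb C^\times$. Put $R=\mathbb C[a_{Y,j}]$, $S=\operatorname{Spec}R$ and $H=\mathbf H\otimes_{\mathbf R}R$. Write $H(p)$ for the fibre at $p\in S$.

By Theorem 2, $H_0=H(0)$ is a twisted group algebra: $b_gb_h=\alpha(g,h)b_{gh}$. Let $A\subset H_0$ be the span of the $b_\lambda$ with $\lambda\in\Lambda$. Let $\Lambda_0$ be the group of $\lambda$ for which $b_\lambda$ is central in $A$.

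**Theorem 3.** Every $H(p)$ is Noetherian of Gelfand–Kirillov dimension $2n$. It is PI if and only if $[\Lambda:\Lambda_0]<\infty$. In that case it has PI degree
$$d=|W|\,[\Lambda:\Lambda_0]^{1/2}$$
and is finite over its centre $Z(p)$. The spectra of these centres form a flat family of connected reduced affine schemes of finite type and dimension $2n$.

### The method

The guiding idea comes from Braverman, Etingof and Finkelberg [BEF, Theorem 2.10 and Corollary 3.7]. An algebra given by generators can only grow under deformation, while an algebra cut out by a preservation condition can only shrink. It therefore suffices to compare the two at a parameter where they are crossed products.

Their preservation condition uses a polynomial representation, which is not available in type $\tilde E$. We replace it by a condition on an ideal of the algebra itself (Lemma 8). This produces the centre. A second comparison at the crossed product identifies the centre with functions on $\mathcal M$ (§9). To carry out these comparisons we first need a filtration with finite-rank free pieces, which we construct in §2.

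## 2. Freeness

For $x,y\in X^\circ$, let $P(x,y)$ be the $\mathbf R$-module generated by pairs $(\gamma,g)$, with $\gamma$ a homotopy class from $x$ to $gy$, modulo the following relations.

Suppose $\gamma=\gamma'\gamma''$, with the junction near a generic point of $Y$. Let $\gamma^{(j)}$ follow $\gamma'$, turn about $Y$ through $2\pi j/e_Y$, and follow $s_Y^j\gamma''$. We impose

$$(\gamma^{(e_Y)},g)=\delta_Y(\gamma,g)+\sum_{j=1}^{e_Y-1}a_{Y,j}(\gamma^{(j)},s_Y^jg).\tag{2}$$

Then $P(x,x)=\mathbf H$, and a path from $x$ to $y$ identifies $P(x,y)$ with $\mathbf H$.

### The flat case

Let $X=V$. Suppose $\mathcal A$ is a locally finite $\Gamma$-invariant arrangement of *real* affine hyperplanes such that each mirror lies in at least two of them. Give the hyperplanes positive integer weights, constant on orbits.

Call a path *transverse* if its ends lie in chambers, it avoids faces of codimension at least two, and it crosses hyperplanes transversally. Its homotopy class in $V^\circ$ depends only on its ends and its sequence of chambers. Its length $|\gamma|$ is the weighted number of crossings. It is *minimal* if it crosses no hyperplane twice.

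The next lemma extends the reduced-word argument of Etingof and Rains [ER].

**Lemma 4.** Let $x,y$ lie in chambers, and choose a minimal path $\gamma_h$ from $x$ to $hy$ for each $h\in\Gamma$. Let $\gamma$ be a transverse path from $x$ to $gy$. Work modulo the span of the $(\gamma_h,h)$ with $|\gamma_h|<|\gamma|$. If $\gamma$ is not minimal, then $(\gamma,g)\equiv0$. If $\gamma$ is minimal, then $(\gamma,g)$ is congruent to $(\gamma_g,g)$ times a Laurent monomial in the $\delta_Y$.

*Proof.* A *flip* replaces half of the cycle of chambers around a codimension-two face by the other half.

Any two minimal paths with the same ends are related by flips (see [Sal]). For straight segments between two given chambers, this follows by moving the endpoints generically. In general, a generic segment from $x$ through the last wall of a minimal path has the same last step, so induction reduces the path to a straight one.

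A flip about a face lying in no mirror is a homotopy. Consider a flip about a face in a mirror $Y$. We may take the two halves to be small arcs through angles $-\pi$ and $\pi$. By (2), one path equals $\delta_Y$ times the other, plus a combination of paths in which the arc has angle $-\pi+2\pi j/e_Y$, for $0<j<e_Y$, and the remaining part is moved by $s_Y^j$.

These additional paths are strictly shorter. Indeed, moving the remaining part preserves its length. The new arc is a half circle with an arc of angle at least $2\pi/e_Y$ removed. The removed arc meets a hyperplane, because $s_Y$ permutes the hyperplanes containing $Y$.

Induction on $|\gamma|$ now proves the claim for minimal paths. If $\gamma$ is not minimal, let $C\to C'$ be its first step across a hyperplane already crossed. There is a minimal path from $x$ to $C$ whose last step is $C'\to C$. Flip the initial part of $\gamma$ into that path. The resulting backtrack $C',C,C'$ can be cancelled, and induction applies. ∎

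A suitable arrangement exists for every finite linear group. Thus, for such a group and generic $x,y$, the straight segments span $P(x,y)$.

### Proof of Theorem 2

*Independence.* Etingof proved that the Hecke algebra of a finite group acting on a connected complex manifold with $\pi_2\otimes\mathbb Q=0$ is a flat formal deformation of the group algebra of the orbifold fundamental group [E, Theorem 3.7]. Apply this to $X/\Gamma'$, with $\Gamma'$ torsion-free and normal of finite index. The ring $\mathbf R$ embeds in the formal parameter ring. Hence any lifts $b_g$ of the elements of $\Gamma$ are linearly independent.

*Spanning.* Choose $x'\notin\Gamma x$ generically, so that all geodesics $[x,gx']$ avoid the mirrors. Call $(\gamma,g)$ *bad* if it is not in their span in $P(x,x')$.

Suppose bad paths exist, and let $r$ be the infimum of their Riemannian lengths. Parametrize them by arc length. The uniform limits on $[0,r]$ of bad paths whose lengths tend to $r$ form a nonempty compact set. Choose such a limit $\gamma=\lim\gamma_i$, and a time $t_0\le r$ with $\operatorname{dist}(x,\gamma(t_0))=t_0$, so that $t_0$ is maximal. We have $t_0>0$, since paths can be straightened in a mirror-free ball about $x$. Put $z=\gamma(t_0)$.

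Use normal coordinates at $z$, in which $\Gamma_z$ acts linearly. By the Gauss lemma, the squared length of a vector $v$ at a nearby point $y$ is at most $|v|^2+C|y\wedge v|^2$, for a constant $C>0$.

Choose $\epsilon<t_0$ so small that $C\epsilon^2<1$, this estimate holds on $B(z,2\epsilon)$, every mirror meeting that ball contains $z$, and the ball contains no point of $\Gamma x'\setminus\{z\}$. A coordinate chord of the $\epsilon$-sphere at distance $\rho$ from $z$ has length at most
$$2\sqrt{(\epsilon^2-\rho^2)(1+C\rho^2)}.$$
This is less than $2\epsilon$ unless the chord is a diameter.

For large $i$, the path $\gamma_i$ reaches the $\epsilon$-sphere after time $t_0$. Otherwise it would end at $z$ and be homotopic to the geodesic $[x,z]$. Let $y_i'$ be the first such point, and put $y_i=\gamma_i(t_0-\epsilon)$. The piece from $y_i$ to $y_i'$ lies in $B(z,2\epsilon)$ and has length at least $2\epsilon-o(1)$.

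Perturb $\gamma_i$ slightly and apply Lemma 4 to $\Gamma_z$. This expresses the piece as a combination of chords $[y_i,wy_i']$, $w\in\Gamma_z$, with the rest of the path moved by $w$. At least one resulting path is bad. Pass to a subsequence on which its chords converge.

By the definition of $r$, the limit chord has length at least $2\epsilon$, so it is a diameter. The new bad paths therefore have lengths tending to $r$, and a limit that is geodesic on $[0,t_0+\epsilon]$. Geodesics in $X$ minimize distance, so this contradicts the choice of $t_0$. ∎

## 3. Leading terms

From now on $\Gamma$ is crystallographic. Take $\mathcal A$ to be the union of finitely many orbits of hyperplanes with $\Lambda$-rational directions. Choose enough of them that:

- chambers are bounded;
- every nonempty fixed space $V^g$, $g\ne1$, is an intersection of hyperplanes;
- every $\ker(w-1)$, $1\ne w\in W$, is parallel to a hyperplane.

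Let $b_g$ be the basis given by minimal paths from $x$ to $gx$, and let $|g|$ be their lengths. By Lemma 4, the spaces $H_{\le k}=\operatorname{span}\{b_g:|g|\le k\}$ form an algebra filtration. Its associated graded algebra does not depend on $a$:

$$\operatorname{gr}H=R\otimes\mathcal N,\qquad \mathcal N=\operatorname{gr}H_0.\tag{3}$$

Explicitly, $\bar b_g\bar b_h=\alpha(g,h)\bar b_{gh}$ if $|gh|=|g|+|h|$, and the product is zero otherwise.

Co-orient each parallel class $\phi$ of hyperplanes. Let $k_\phi(g)$ be the signed weighted number of hyperplanes in that class separating $x$ from $gx$. Then

$$|g|=\sum_\phi|k_\phi(g)|,\qquad k_\phi(\lambda g)=k_\phi(\lambda)+k_\phi(g)\quad(\lambda\in\Lambda).\tag{4}$$

On $\Lambda$, the function $k_\phi$ is independent of $x$, and it extends to a linear form defining the direction of $\phi$. In particular $|\lambda|$ is $W$-invariant. The kernels of these forms cut $V$ into open cones. By the third condition on $\mathcal A$, the group $W$ permutes these cones freely.

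For a subgroup $\Lambda'\subset\Lambda$ of finite index, let $\mathcal N_{\Lambda'}$ be the span of the $\bar b_\lambda$ with $\lambda\in\Lambda'$.

**Lemma 5.**

(a) $\mathcal N_{\Lambda'}$ is finitely generated and Noetherian, and $\mathcal N$ is a finite left and right module over it.

(b) If $[\Lambda:\Lambda_0]=\infty$, then $\mathcal N$ is not PI.

(c) If $[\Lambda:\Lambda_0]<\infty$, there is a jointly injective family of surjections $\mathcal N\to\operatorname{Mat}_d(\mathbb C)$.

*Proof.* (a) Gordan's lemma, applied to the closed cones, gives finitely many generators $\bar b_\lambda$. They commute up to nonzero scalars, so the algebra is Noetherian.

Partition $\Gamma$ by the coset $\Lambda'g$ and the signs of the $k_\phi(g)$. By Dickson's lemma, in each part the vectors $(|k_\phi(g)|)_\phi$ have finitely many minimal elements. Choose representatives $g_i$ for them. By (4), every $g$ equals some $\lambda g_i$ with $\lambda\in\Lambda'$ and $|g|=|\lambda|+|g_i|$. This proves left finiteness. Taking inverses gives right finiteness.

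(b) The lattice points in an open cone generate $\Lambda$. So the cone contains $\lambda,\mu$ for which the commutator of $b_\lambda$ and $b_\mu$ is not a root of unity. Then $\bar b_\lambda,\bar b_\mu$ generate a quantum plane that is not PI.

(c) Fix an open cone $\Sigma$, on which $k_\phi$ has sign $\varepsilon_\phi$. Put $h(g)=\sum\varepsilon_\phi k_\phi(g)$. We have $h(gg')\le h(g)+|g'|$. Equality holds exactly when every hyperplane between $gx$ and $gg'x$ is crossed in the direction of $\Sigma$.

Filter $H_0$ by $h$. The associated graded space is an $(A,\mathcal N)$-bimodule with basis $m_g$. Here $m_g\bar b_{g'}$ equals $\alpha(g,g')m_{gg'}$ when equality holds above, and is zero otherwise. If $g_i$ are representatives of $\Gamma/\Lambda$, the $m_{g_i}$ form a left $A$-basis. We obtain a homomorphism $\pi_\Sigma:\mathcal N\to\operatorname{Mat}_{|W|}(A)$.

These maps are jointly injective. Indeed, given $g$, choose $\Sigma$ with $gx-x$ in its closure. Then $m_1\bar b_g\ne0$, and distinct $g$ contribute distinct basis vectors.

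Let $\lambda$ be deep inside $\Sigma$, and put $g=g_i^{-1}\lambda g_j$. The displacement from $g_{i'}x$ to $g_{i'}gx$ is $w\lambda+O(1)$, where $w$ is the linear part of $g_{i'}g_i^{-1}$. It is deep inside $\Sigma$ if $i'=i$, and deep inside a different cone otherwise. Hence $\pi_\Sigma(\bar b_g)$ is a nonzero multiple of $b_\lambda$ times the $(i,j)$ matrix unit.

The algebra $A$ is Azumaya of degree $[\Lambda:\Lambda_0]^{1/2}$ over a Laurent polynomial ring. The deep lattice points represent every class modulo $\Lambda_0$. Composing the $\pi_\Sigma$ with the simple representations of $A$ therefore gives the required family. ∎

The number of $g$ with $|g|\le k$ grows like $k^{2n}$. So (3) and Lemma 5 show that every $H(p)$ is Noetherian of Gelfand–Kirillov dimension $2n$. They also show that it is not PI when $[\Lambda:\Lambda_0]=\infty$, since multilinear identities pass to associated graded algebras.

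## 4. Monodromy representations

Let $\tilde\Gamma=\bigcup_g\mathbb C^\times b_g\subset H_0$. This is a central extension of $\Gamma$, and $B$ maps to it. Consequently $B$-modules are the same as $\tilde\Gamma$-equivariant local systems on $V^\circ$ on which $\mathbb C^\times$ acts tautologically. A braid acts on the fibre at $x$ by its image in $\tilde\Gamma$, followed by parallel transport back along its path.

Pure braids map to scalars. Thus all braid reflections about $Y$ have the same image $\sigma_Y$. Writing $\operatorname{Ad}_g$ for conjugation by $b_g$, we have $\operatorname{Ad}_g\sigma_Y=\sigma_{gY}$.

Let $\xi_Y$ be an affine equation of $Y$. For small complex numbers $c=(c_{Y,j})$, constant on orbits, put
$$R_Y=\sum_{j=1}^{e_Y-1}c_{Y,j}\sigma_Y^j.$$

The following lemma holds equally for finite $\Gamma$.

**Lemma 6.** Let $M$ be a finite-dimensional $H_0$-module. Let $\Omega$ be a closed holomorphic $\operatorname{End}M$-valued one-form on $V^\circ$ with $g^*\Omega=\operatorname{Ad}_g\Omega$. Suppose $\Omega-R_Y\,\mathrm d\xi_Y/\xi_Y$ is holomorphic at generic points of each mirror $Y$.

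Then $\Omega\wedge\Omega$ is holomorphic on $V$. If it vanishes, the monodromy of $\mathrm d+\Omega$ is an $H(p(c))$-module. The map $c\mapsto p(c)$ is a biholomorphism between neighbourhoods of $0$, independent of $M$ and $\Omega$.

*Proof.* Write $\Omega=R_Y\,\mathrm d\xi_Y/\xi_Y+\Omega'$. By equivariance under $s_Y$, the pullback of $\Omega'$ to $Y$ commutes with $\sigma_Y$, hence with $R_Y$. So $(\mathrm d\xi_Y/\xi_Y)\wedge[R_Y,\Omega']$ has no pole. Hartogs' theorem gives the first claim.

On a disc normal to $Y$, a unique holomorphic gauge transformation equal to $1$ at the centre carries the connection to $\mathrm d+R_Y\,\mathrm d\xi_Y/\xi_Y$. This uses that the eigenvalues of $R_Y$ are small. By uniqueness the transformation is equivariant. So a braid reflection acts by a conjugate of $\sigma_Y\exp(2\pi iR_Y/e_Y)$.

This operator is semisimple, with eigenvalues among
$$v\exp\Big(\frac{2\pi i}{e_Y}\sum_jc_{Y,j}v^j\Big),\qquad v^{e_Y}=\delta_Y.$$
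The product of these $e_Y$ numbers is independent of $c$. Thus (1) holds with the given $\delta_Y$ and some $a=p(c)$. By the Vandermonde determinant, $c$ is a local coordinate on tuples of roots with that product. The roots are distinct, so $p(c)$ is also such a coordinate. ∎

For the rest of this section and in §5, assume $[\Lambda:\Lambda_0]<\infty$. Write $Z(A)=\mathcal O(\mathbb T)$, where $\mathbb T$ is a torsor under $\operatorname{Hom}(\Lambda_0,\mathbb C^\times)$. The centre of $H_0$ is $Z_0=\mathcal O(\mathbb T)^W$. For $w\ne1$ the map $w-1$ has real rank at least two, so $W$ acts freely on $\mathbb T$ outside codimension two.

For $\chi\in\mathbb T$, let $E_\chi$ be the simple $A$-module over $\chi$, and put $M_\chi=H_0\otimes_AE_\chi$. If $\chi$ has trivial stabilizer, $M_\chi$ is the only simple module over its orbit, and it has dimension $d$.

The group $W$ fixes a point of the real affine space $\mathbb T/\operatorname{Hom}(\Lambda_0,S^1)$. Let $\Xi$ be the set of points with trivial stabilizer in the corresponding compact torus. It is Zariski dense in $\mathbb T$, so the $M_\chi$ with $\chi\in\Xi$ are jointly faithful.

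**Proposition 7.** For $\chi\in\Xi$, the module $M_\chi$ deforms to an $R$-algebra map $\rho_\chi:H\to\operatorname{End}(M_\chi)[[a]]$.

*Proof.* We use a twisted form of the elliptic Dunkl connection of Etingof and Ma [EM].

As an $A$-module, $M_\chi=\bigoplus_{v\in W}M^v$, with pairwise non-isomorphic simple summands. Say that an endomorphism has *type $w$* if it sends each $M^v$ into $M^{wv}$. The action $\operatorname{Ad}_\Lambda$ preserves types, and all its invariants have type $1$. By the choice of $\Xi$, it is a sum of unitary characters.

Let $w\in W$ be a complex reflection, and let $\xi_w$ be a linear form with kernel $\ker(w-1)$. Consider the endomorphisms of type $w$ fixed by $\Lambda\cap\ker\xi_w$. They define a sum of nontrivial degree-zero line bundles on the elliptic curve $\mathbb C/\xi_w(\Lambda)$. This bundle has $H^0=H^1=0$, so principal parts can be prescribed uniquely.

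There is therefore a unique $\Lambda$-equivariant form $\Omega_w=f_w(\xi_w)\,\mathrm d\xi_w$ of type $w$ with the following poles. Whenever $s_Y^j$ has linear part $w$, it has at most a simple pole along $Y$, with residue $c_{Y,j}\sigma_Y^j$. It has no other poles.

By uniqueness, $\Omega=\sum_w\Omega_w$ is $\Gamma$-equivariant. By Lemma 6, $\Omega\wedge\Omega$ is holomorphic. It is bounded, by unitarity, and therefore constant. Its values are then $\Lambda$-invariant, so they have type $1$. But its type $1$ part is $\sum_w\Omega_w\wedge\Omega_{w^{-1}}=0$, since both factors are multiples of $\mathrm d\xi_w$.

Now take the Taylor expansion of the monodromy in $a=p(c)$. ∎

## 5. The centre

Let $\hat H$ be the $a$-adic completion of $H$. Put $\Pi_0=\prod_{\chi\in\Xi}\operatorname{End}M_\chi$ and $\Pi=\Pi_0[[a]]$. The $\rho_\chi$ give a map $\hat H\to\Pi$ sending $b_g$ to $b_g+O(a)$. Hence this map is injective, and the lowest-order coefficients of any element of its image lie in $H_0$. In particular, $H$ and all $H(p)$ satisfy the identities of $d\times d$ matrices.

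Consider the Capelli polynomial
$$f(\mathbf x)=\sum_{\pi\in S_{d^2}}\operatorname{sgn}(\pi)\,y_0x_{\pi(1)}y_1\cdots x_{\pi(d^2)}y_{d^2},$$
where $\mathbf x$ denotes all the arguments. Its values span $\operatorname{Mat}_d(\mathbb C)$, and it vanishes on smaller matrix algebras. Let $I\subset H$ be the ideal spanned by its values, with images $I(p)\subset H(p)$ and $I_0\subset H_0$.

Put $f_b(\mathbf x)=\frac1d\sum_{i=1}^{d^2}f(\dots,bx_i,\dots)$. On $d\times d$ matrices we have Razmyslov's identity

$$f_b(\mathbf x)=\operatorname{Tr}(b)\,f(\mathbf x).\tag{5}$$

Indeed, $f$ is alternating in the $d^2$ variables $x_i$, and left multiplication by $b$ has trace $d\operatorname{Tr}b$.

**Lemma 8.** $\hat H=\{z\in\Pi:zI\subset\hat H\}$.

*Proof.* First let $z\in\Pi_0$ satisfy $zI_0\subset H_0$. The finite $Z_0$-module $H_0/I_0$ is supported on the non-free orbits. So $\mathfrak a=I_0\cap Z_0$ has zero set of codimension at least two, disjoint from $\Xi$. Choose nonzero $\varphi,\varphi'\in\mathfrak a$ that are coprime in $\mathcal O(\mathbb T)$.

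The equality $(z\varphi)\varphi'=(z\varphi')\varphi$ holds in the free $\mathcal O(\mathbb T)$-module $H_0$. Hence $z\varphi=h\varphi$ for some $h\in H_0$. Then $(z-h)\mathfrak a$ lies in $H_0$ and is killed by $\varphi$, so it is zero. Since $\mathfrak a$ has no zero in $\Xi$, we get $z=h$.

Now let $z\in\Pi$ satisfy $zI\subset\hat H$. Its lowest-order coefficients multiply $I_0$ into $H_0$, so they lie in $H_0$. Subtract an element of $\hat H$ with those lowest-order coefficients, and repeat. The process converges in $\hat H$. ∎

We next pass from power series back to polynomials.

**Lemma 9.** Let $E$ be an $R$-module and $z\in E\otimes_RH$. Let $\mathbf x$ run through tuples of basis elements $b_g$, and write $|\mathbf x|$ for their total length.

(a) If $zf(\mathbf x)\in E\otimes H_{\le k+|\mathbf x|}$ for all $\mathbf x$, then $z\in E\otimes H_{\le k}$.

(b) If $zf(\mathbf x)=0$ for all $\mathbf x$, then $z=0$.

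*Proof.* Otherwise, by (3), the leading term of $z$ in $E\otimes_{\mathbb C}\mathcal N$ is killed by all values of $f$ on $\mathcal N$. By Lemma 5(c), these values have zero common annihilator. ∎

**Proposition 10.** There is an $R$-linear map $\operatorname{tr}$ from $H$ to its centre $Z$ such that $\rho_\chi(\operatorname{tr}b)=\operatorname{Tr}\rho_\chi(b)$. It preserves $H_{\le k}$, for every choice of positive weights. The map $\frac1d\operatorname{tr}$ projects $H$ onto $Z$, and each $H(p)$ onto $Z(p)$.

*Proof.* For $b\in H_{\le k}$, let $z=(\operatorname{Tr}\rho_\chi(b))_\chi\in\Pi$. By (5),
$$zf(\mathbf x)=f_b(\mathbf x)\in H_{\le k+|\mathbf x|}.$$
Lemma 8 gives $z\in\hat H$. Lemma 9(a), with $E=R/(a)^i$ for all $i$, gives $z\in\mathbb C[[a]]\otimes_RH_{\le k}$. Lemma 9(b), with $E=\mathbb C[[a]]/R$, then gives $z\in H_{\le k}$. Define $\operatorname{tr}b=z$.

If $b$ is central in $H$ or in $H(p)$, then $f_b=d\,bf$. So $\operatorname{tr}b=d\,b$ by Lemma 9(b). ∎

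*End of the proof of Theorem 3.* The map $\operatorname{gr}(\operatorname{tr})$ is determined by the identity $\operatorname{gr}(\operatorname{tr})(\bar b)\,f=f_{\bar b}$ in $R\otimes\mathcal N$. It is therefore independent of $a$. Taking images gives

$$\operatorname{gr}Z=R\otimes\mathcal N_{\Lambda_0}^W,\qquad \operatorname{gr}Z(p)=\mathcal N_{\Lambda_0}^W.$$

The algebra $\mathcal N_{\Lambda_0}$ is commutative. By Lemma 5(a) and Noether's theorem, $\mathcal N_{\Lambda_0}^W$ is finitely generated and $\mathcal N$ is finite over it. Hence $Z$ is finitely generated and $H$ is finite over $Z$.

By Proposition 10, $Z$ is a direct summand of the free $R$-module $H$, with fibres $Z(p)$. These have dimension $2n$. By Lemma 5(c), $\operatorname{gr}Z(p)$ is reduced, and its degree-zero part is $\mathbb C$. So $Z(p)$ is reduced and has no nontrivial idempotents.

Lemma 5(c) also shows that $H(p)$ is semiprime. Being finite over a finitely generated centre, it has zero Jacobson radical. If $z$ kills all $d$-dimensional simple modules, then $zI(p)$ kills all simple modules. Thus $zI(p)=0$, and $z=0$. Together with (5), this proves:

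$$\text{The $d$-dimensional simple $H(p)$-modules are jointly faithful, and $\operatorname{tr}b$ acts on each by $\operatorname{Tr}b$.}\tag{6}$$

In particular the PI degree is exactly $d$. ∎

## 6. Global dimension

For a face $F$ of $\mathcal A$, let $O_F$ be its open star. This is convex, and it meets only those mirrors that contain $F$. The stabilizer $\Gamma_F$ fixes the barycentre of $F$, so it fixes $F$ pointwise by the second condition on $\mathcal A$.

Let $H_F$ be the Hecke algebra of $\Gamma_F$ over $R$. It is free of rank $|\Gamma_F|$, and at $p=0$ it is a twisted group algebra. So all the $H_F$ are separable over a Zariski neighbourhood of $0$. In this section we work over that neighbourhood.

**Proposition 11.** For very general $p$, the algebra $H(p)$ has global dimension at most $2n$.

*Proof.* We use a cellular resolution modelled on the one for affine Hecke algebras in [OS]. Take all weights equal to $1$.

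Let $K_i$ be generated by symbols $(\gamma,F,\gamma',g)$. Here $F$ is an oriented $i$-dimensional face, $\gamma$ runs in $V^\circ$ from $x$ to a point of $O_F$, and $\gamma'$ runs from that point to $gx$. We impose three kinds of relations.

- Reversing the orientation of $F$ changes the sign.
- A path in $O_F\cap V^\circ$ may be moved from the end of $\gamma$ to the start of $\gamma'$.
- Relation (2) holds in each path. When it is applied to $\gamma$, the element $s_Y^j$ also moves $F$, $\gamma'$ and $g$.

Thus $K_i$ is a sum of the projective bimodules $H\otimes_{H_F}H$, one for each orbit of $i$-faces. The cellular boundary and concatenation give a complex $K_\bullet\to H$. Filter it by $|\gamma|+|\gamma'|$.

Let $C_F\subset O_F$ be the chamber on the same side as $x$ of every hyperplane containing $F$. Let $b(F,g)$ be a symbol made of minimal paths from $x$ to $C_F$ and from $C_F$ to $gx$. Its length is
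$$|g|+2\,\#\{\text{hyperplanes strictly separating $F$ from both $x$ and $gx$}\}.$$

Every chamber in $O_F$ can be reached by a minimal path that goes to $C_F$ and then stays in $O_F$. Apply Lemma 4 to $\gamma$, slide the junction back to $C_F$, and apply Lemma 4 to $\gamma'$. By induction, $(K_i)_{\le k}$ is spanned by the $b(F,g)$ of length at most $k$.

At $p=0$, concatenation maps $K_\bullet$ to the cellular chain complex of $V$ tensored with $H_0$. It sends $b(F,g)$ to a nonzero multiple of $[F]\otimes b_g$. So the $b(F,g)$ are independent at $p=0$. Since $K_i$ is projective over the parameter ring, they form a basis.

Thus $(K_\bullet)_{\le k}\to H_{\le k}$ is a complex of finite free modules. At $p=0$ it is the sum, over $|g|\le k$, of the augmented chain complexes of the sets
$$\{y:\text{ at most $(k-|g|)/2$ hyperplanes strictly separate $y$ from both $x$ and $gx$}\}.$$
These are closed subcomplexes, star-shaped about $x$. So the complex is exact at $0$, and hence on a Zariski neighbourhood of $0$.

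For very general $p$ this holds for all $k$. Then $H(p)$ has a projective bimodule resolution of length $2n$. ∎

## 7. Proof of freeness and of parts 1, 2, 3 and 5

Let $G=\langle U_1,\dots,U_m\mid U_k^{e_k}=1,\ U_1\cdots U_m=1\rangle$, acting on the Euclidean or hyperbolic plane. Let $\Gamma=S_n\ltimes G^n$ act on the $n$-th power of that plane. The mirrors are $\{x_i=z\}$, with $z$ a rotation centre, and $\{x_i=\gamma x_j\}$, with $\gamma\in G$ and $i\neq j$.

The group $B$ is the braid group of the sphere with $m$ punctures. By [EGO, §3], $H_n$ is obtained from $\mathbf H$ by extension of scalars. Theorem 2 therefore gives its freeness.

Now let $D$ be affine. Then $G=\mathbb Z_\ell\ltimes L$ for a lattice $L\subset\mathbb C$. We have $\Lambda=L^n$ and $W=S_n\ltimes\mathbb Z_\ell^n$. We take $0$ to lie over the $m$-th puncture.

The constants in (1) are $\delta=1$ for the $T_i$, and $\delta_k=(-1)^{e_k-1}\prod_ju_{kj}$ for $U_k$. Also
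$$H_0=S_n\ltimes(\mathbb C_\alpha G)^{\otimes n},$$
where $\mathbb C_\alpha G$ has relations $U_k^{e_k}=\delta_k$ and $U_1\cdots U_m=1$.

The commutator of lifts of a basis of $L$ is the loop around a period parallelogram. That parallelogram contains $\ell/e_k$ rotation centres of type $k$. With a suitable orientation, the commutator is therefore

$$\prod_k\delta_k^{\ell/e_k}=q^{-1}.\tag{7}$$

The signs cancel because $\sum_k(1-1/e_k)=2$. Thus $\Lambda_0=N\Lambda$ if $q$ has order $N$, and $\Lambda_0=0$ if $q$ is not a root of unity. Theorem 3 now gives parts 1–3.

Rescale the $U_k$ by scalars with product $1$, so that $\delta_k=1$ for $k<m$. Then $\delta_m=q^{-1}$ by (7). All the remaining statements are invariant under rescaling, so it suffices to prove them with this normalization. The same calculation shows that a central extension of $G$ by $\mathbb C^\times$ is determined by its commutator on $L$.

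For $q=1$, we replace $S$ by its finite cover with coordinates $(u,t)$. Let $p_0$ be the point $u_{kj}=\exp(2\pi ij/e_k)$, $t=1$. The cover is étale there, and $H(p_0)=\mathbb C\Gamma$.

*Proof of part 5.* Each $M_\chi$ is the regular $W$-module. By Nakayama's lemma, $\rho_\chi$ restricts to the regular module of $\mathsf H$ over $\mathbb C[[a]]$. So $\operatorname{tr}$ restricts to the regular character of $\mathsf H$. By (6), every $d$-dimensional simple $H(p)$-module has that character on $\mathsf H$.

In particular, $\mathbf e$ has rank one on each such module. Checking on these modules gives
$$\operatorname{tr}(z\mathbf e)=z\quad(z\in Z(p)),\qquad \operatorname{tr}(b)\mathbf e=b\quad(b\in\mathbf eH(p)\mathbf e).$$
Thus $\operatorname{tr}$ is inverse to the Satake map. ∎

## 8. Proof of part 4

Let $q$ have order $N$. Choose $c$ small, with $1$ and the parameters $c_{Y,j}$ (for $Y$ in a set of orbit representatives) linearly independent over $\overline{\mathbb Q}$. Let $M$ be a simple $H(p(c))$-module of dimension $r\le d$. We show that $r=d$ by attaching a vector bundle to $M$ and computing its index.

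**Step 1: the bundle.** For a face $F$ and an $H_F(0)$-module $\tau$, consider the Knizhnik–Zamolodchikov connection
$$\mathrm{KZ}_F(\tau)=\mathrm d+\sum_{Y\supset F}R_Y\frac{\mathrm d\xi_Y}{\xi_Y}.$$
Its curvature is holomorphic by Lemma 6. The coefficients of the curvature are homogeneous of degree $-2$ about a point of $F$, so they vanish.

For small $c$, monodromy is an equivalence from finite-dimensional $H_F(0)$-modules to finite-dimensional $H_F(p(c))$-modules. Indeed, simple modules remain simple and distinct, and the two algebras have the same dimension.

Over $O_F\cap V^\circ$, the local system of $M$ is therefore isomorphic to some $\mathrm{KZ}_F(\tau)$. The resulting trivialization is unique up to a constant matrix. It extends the bundle over $O_F$, and it defines a canonical holomorphic connection $\nabla_F=\mathrm d$ there.

These extensions agree at generic points of mirrors, by the uniqueness of logarithmic extensions whose residues have small eigenvalues. By Hartogs' theorem they agree everywhere. We obtain a $\tilde\Gamma$-equivariant holomorphic bundle $\mathcal E$ of rank $r$ on $V$. It has an invariant flat logarithmic connection $\nabla$ with residues $R_Y$.

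If $b\in\tilde\Gamma$ lifts an element $h$ of finite order, let $\psi(b)$ be its trace on a fibre over $V^h$. This is independent of the fibre and invariant under conjugation.

**Step 2: $\psi(b)=0$ whenever $h\ne1$.** This is a global version of a trace argument of Etingof and Ginzburg [EG].

Let $g\in\Gamma$ have finite order, and suppose it acts on a set $Q$ of coordinates by a plain cyclic permutation. Let $v$ be the indicator vector of $Q$, and choose a complex line $\mathfrak l\subset V^g$ parallel to $v$. Let $G_Q$ be the diagonal copy of $G$ acting on these coordinates. Its lifts to $H_0$ commute with $b_g$.

The operator $\nabla_v$ has no poles along mirrors parallel to $v$. So it defines a logarithmic connection on $\mathcal E|_{\mathfrak l}$ that commutes with $b_g$. The lifts of $NL\subset G_Q$ commute with each other. Hence each eigenbundle of $b_g$ descends, with its connection, to the elliptic curve $\mathfrak l/NLv$.

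On each eigenbundle the sum of the traces of the residues is an integer. Multiplying by the eigenvalues and adding gives
$$\sum_Y\sum_jc_{Y,j}\,\psi(b_g\sigma_Y^j)\in\overline{\mathbb Q}.$$
Here $Y$ runs over the mirrors transverse to $\mathfrak l$, modulo $NLv$. The values of $\psi$ in this sum are algebraic. By the choice of $c$, for each orbit $\mathcal C$ of mirrors and each $j$,

$$\sum_{Y\in\mathcal C}\psi(b_g\sigma_Y^j)=0,\tag{8}$$

with the same convention on $Y$.

Suppose first that $h\in S_n\ltimes G^n$ has a cycle $Q$ whose cycle product in $G$ is nontrivial. After conjugation, $h=gs_Y^j$, with $g$ as above and $Y=\{x_i=z\}$, $i\in Q$. The group $G_Q$ and the cyclic permutation of $Q$ together permute transitively the mirrors occurring in (8). All terms are therefore equal, and $\psi(b_h)=0$.

Every other element of finite order is conjugate to a permutation. Suppose $\psi(h)\ne0$ for some permutation $h\ne1$, and choose one whose longest cycle has the greatest possible length $k\ge2$. Obtain $g$ by splitting that cycle into a cycle $Q$ of length $k-1$ and a fixed point. Apply (8) to the mirrors $Y=\{x_i=\gamma x_j\}$. For a transverse mirror we may assume $i\in Q$. There are three cases.

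- If $j\in Q$, then $\gamma\ne1$ and $gs_Y$ has a nontrivial cycle product. The term vanishes.
- If $j$ lies in another cycle of length at least two, then $gs_Y$ is conjugate to a permutation with a cycle longer than $k$. The term vanishes.
- If $j\notin Q$ is a fixed point, then $g\sigma_Y$ is conjugate to $h$ in $\tilde\Gamma$.

The third case occurs. So a positive multiple of $\psi(h)$ is zero, a contradiction.

**Step 3: a connection with small curvature.** Choose a $\Gamma$-equivariant smooth partition of unity $\{\varphi_F\}$. Take $\varphi_F$ compactly supported in the open star of the barycentre of $F$ in the barycentric subdivision. Put $\nabla'=\sum_F\varphi_F\nabla_F$.

Near any point the contributing faces form a chain. If $F_0$ is its smallest face, then $O_F\subset O_{F_0}$ for all $F$ in the chain. Use the trivialization $\mathrm{KZ}_{F_0}(\tau)$. In it, $\nabla_F$ is the transform of $\mathrm d$ by any equivariant isomorphism
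$$\Psi_c:\mathrm{KZ}_F(\tau|_{H_F(0)})\longrightarrow\mathrm{KZ}_{F_0}(\tau)|_{O_F}.$$

Average the identity map with the separability idempotent of $H_F$. This gives a choice of $\Psi_c$ that is holomorphic in $c$, with $\Psi_0=1$. As $c\to0$, it tends to $1$ locally uniformly off the mirrors, and hence on $O_F$ by the maximum principle. Its derivatives converge too.

So the curvature of $\nabla'$ tends to zero in these trivializations. The convergence is uniform in $M$, because there are finitely many orbits of chains and finitely many isomorphism classes of $\tau$ of dimension at most $d$.

**Step 4: the index.** Let $\mathcal L$ be the trivial line bundle on $\mathbb C$ with metric $\exp(-\kappa|z|^2)$. Rigid motions act on it projectively. The commutator of lifts of a basis of $L$ is $\exp(\pm2\pi i\theta)$, where $\theta$ is the integral of the Chern form over a period parallelogram.

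By §7, we can choose $\kappa$ so that this projective action has cocycle inverse to that of $\mathbb C_\alpha G$. This fixes $\theta$ only modulo $\mathbb Z$. We may therefore take $\theta=k/N$ with $k$ prime to $d$.

Then $\mathcal E\otimes\mathcal L^{\boxtimes n}$ is $\Gamma$-equivariant. It descends to a $W$-equivariant bundle $\mathcal F$ on the complex torus $\mathcal T=V/\Lambda$. The holomorphic Lefschetz formula [AS] gives

$$\sum_i(-1)^i\dim H^i(\mathcal T,\mathcal F)^W=\frac1{|W|}\sum_{w\in W}\int_{\mathcal T^w}\frac{\operatorname{ch}_w(\mathcal F)}{\det(1-w^{-1}\mid V/V^w)}.$$

Compute the Chern character forms using $\nabla'$. By Steps 2 and 3, the terms with $w\ne1$ tend to zero with $c$, and the term with $w=1$ tends to $r\theta^n$. Hence
$$\frac{r\theta^n}{|W|}=\frac{rk^n}{d}$$
is within $o(1)$ of an integer, uniformly in $M$. For sufficiently small $c$ this forces $d\mid r$. So $r=d$.

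**Conclusion.** We have shown that $I(p)=H(p)$ on a Zariski dense set of parameters. The set where this fails is the image of the support of $H/I$ in $\operatorname{Spec}Z$, so it is constructible. It therefore lies in a proper closed subset of $S$.

Outside that subset, $H(p)$ satisfies the identities of $d\times d$ matrices and all its simple modules have dimension $d$. By the Artin–Procesi theorem [Ro], it is Azumaya.

For very general $p$ it also has finite global dimension, by Proposition 11. Since $H(p)$ is projective over $Z(p)$, the residue field at every closed point then has finite projective dimension over $Z(p)$. Thus $Z(p)$ is regular. The set of parameters with singular fibre is constructible, so this holds for generic $p$. Connectedness, from Theorem 3, gives irreducibility. ∎

## 9. Proof of part 6

Let $q=1$ and let $p=(u,t)$ be generic. By part 4 and §7, every simple module $M$ has the regular character on $\mathsf H$. Since $\mathsf H$ is semisimple, $M$ is the regular $\mathsf H$-module.

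**The map.** We recall the construction of [EGO]. The elements $T_1^{-1}U_mT_1,T_2,\dots,T_{n-1}$ generate an Ariki–Koike algebra $\mathsf H'$ for $n-1$ strands. Let $\mathbf e'$ be its symmetrizer. By the defining relations, $\mathsf H'$ commutes with $U_1,\dots,U_{m-1}$, and hence with $U_mJ$. Let $X_1,\dots,X_m$ be these operators on $\mathbf e'M$. Their product is $1$.

Conjugation by $T_{n-1}\cdots T_1$ takes $\mathsf H'$ to the standard subalgebra for $n-1$ strands. It takes $U_mJ$ to the last Jucys–Murphy element. By the branching rule [AK], the simple $\mathsf H$-modules contributing to $\mathbf e'M$ arise by adding a box to the row $(n-1)$ in component $\ell$:

| Added box | Multiplicity in $M$ | Eigenvalue of $X_m$ |
|---|---|---|
| first row | $1$ | $u_{m\ell}t^{2n-2}$ |
| second row | $n-1$ | $u_{m\ell}t^{-2}$ |
| component $j<\ell$ | $n$ | $u_{mj}$ |

Thus $\dim\mathbf e'M=n\ell$, and $X_m$ lies in the required class.

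A monomial $t^b\prod u_{kj}^{\mu_{kj}}$ is constant on $S$ only if $b=0$ and each $\mu_{kj}$ is independent of $j$. For generic $p$, the equation $\det(X_1\cdots X_m)=1$ therefore forces the required multiplicities for the other $X_k$. We have obtained a point $\Phi(M)\in\mathcal M(p)$.

By Procesi's theorem, $\mathcal O(\mathcal M(p))$ is generated by traces of words $\mathsf w$ in $X_1^{\pm1},\dots,X_{m-1}^{\pm1}$. By (6), these pull back to the central elements $\operatorname{tr}(\mathbf e'\mathsf w(U))$. So $\Phi:\operatorname{Spec}Z(p)\to\mathcal M(p)$ is a morphism.

**The target.** For generic $p$ and $0<s<n\ell$, no choice of $s$ eigenvalues from each class has product $1$. Indeed, cancellation of the powers of $t$ requires taking all or none of the eigenvalues involving $u_{m\ell}$. Independence of $j$ then gives $s=n\ell$ or $s=0$.

Under this condition a nonempty character variety is smooth and connected, by [HLR1, Theorem 2.1.5] and [HLR2, Theorem 1.1.1]. Its dimension is $2+(m-2)(n\ell)^2-\sum\mu^2$, where $\mu$ runs over the multiplicities. Here that equals $2n$.

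Since $\dim Z(p)=2n$, it remains to prove that $\Phi^*$ is surjective.

**A coarser filtration.** Let $\mathcal B$ be the union of the $G$-orbits of two non-parallel lines in $\mathbb C$ that have $L$-rational directions and avoid all rotation centres. For $\mu\in L$, let $\|\mu\|$ count the lines of $\mathcal B$ separating $0$ from $\mu$. This is a $\mathbb Z_\ell$-invariant norm.

Include the hyperplanes $\{x_i\in\beta\}$, $\beta\in\mathcal B$, in $\mathcal A$, and call them *special*. Take the base point $x$ close to $0$. Put
$$H_{[k]}=\operatorname{span}\Big\{b_{\lambda w}:\ w\in W,\ \sum_i\|\lambda_i\|\le k\Big\}.$$
This is a free module of finite rank.

Give the special hyperplanes weight $\nu$ and the others weight $1$, and let $\nu\to\infty$. Lemma 4 shows that any path with at most $k$ special crossings lies in $H_{[k]}$. So these spaces form an algebra filtration, and the image of $\mathsf H$ lies in $H_{[0]}$. In the same way, Proposition 10 shows that $\operatorname{tr}$ preserves $H_{[k]}$. Hence $Z\cap H_{[k]}$ is a direct summand of $H_{[k]}$, compatible with specialization.

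**Generators.** Let $\Delta$ be a small disc in the sphere $\mathbb C/G$ containing the $m$-th puncture and the base points $x_2,\dots,x_n$, but not $x_1$. In the standard picture of the braid generators, $U_1,\dots,U_{m-1}$ generate the motions of $x_1$ in the complement of $\Delta$ and the punctures.

For $\mu\in L$, move $x_1$ along the segment to $x_1+\mu$, with small detours around the preimages of $\Delta$ and of the punctures. This gives a word $U^\mu$ in $U_1^{\pm1},\dots,U_{m-1}^{\pm1}$ with $\|\mu\|$ special crossings. Over a neighbourhood of $p_0$ we can therefore define
$$P_\mu=\operatorname{tr}(\mathbf e'U^\mu)\in Z\cap H_{[\|\mu\|]}.$$
For generic $p$ these elements lie in the image of $\Phi^*$.

At $p_0$, the map $\operatorname{tr}$ vanishes on $\Gamma\setminus\Lambda$ and sends $\lambda\in\Lambda$ to $\sum_{w\in W}[w\lambda]$. Hence
$$P_\mu(p_0)=\sum_{i=1}^n\vartheta_\mu^{(i)},\qquad \vartheta_\mu=\sum_{\zeta^\ell=1}[\zeta\mu]\in\mathbb C[L],$$
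where the superscript indicates the tensor factor.

We now use Weyl's argument for power sums, as in [BEF, Lemma 2.7]. At $p_0$, the space $Z\cap H_{[k]}$ is spanned by the sums
$$\sum_{i_1,\dots,i_s\ \mathrm{distinct}}\vartheta_{\mu_1}^{(i_1)}\cdots\vartheta_{\mu_s}^{(i_s)},\qquad \sum_j\|\mu_j\|\le k.$$
We have $\vartheta_\mu\vartheta_{\mu'}=\sum_\zeta\vartheta_{\mu+\zeta\mu'}$. By the triangle inequality, each displayed sum differs from $P_{\mu_1}\cdots P_{\mu_s}$ by sums of the same kind with fewer factors. By induction, products of the $P_\mu$ of total norm at most $k$ span $Z\cap H_{[k]}$ at $p_0$.

By Nakayama's lemma they span it on a Zariski neighbourhood of $p_0$. Choose $k$ so large that $H_{[k]}$ contains a set of algebra generators of $Z$. Then $\Phi^*$ is surjective for generic $p$.

Thus $\Phi$ is a closed embedding of a $2n$-dimensional variety into a smooth irreducible variety of dimension $2n$. It is an isomorphism. This completes the proof of Theorem 1. ∎
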